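\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\def\Z{\mathbb Z}
\def\CB{\mathcal B}\def\CD{\mathcal D}\def\CE{\mathcal E}
\def\CQ{\mathcal Q}\def\CR{\mathcal R}
\def\tA{\widetilde A}\def\tP{\widetilde P}\def\tM{\widetilde M}
\def\tE{\widetilde E}\def\tS{\widetilde S}
\def\tCB{\widetilde{\mathcal B}}\def\tCE{\widetilde{\mathcal E}}
\def\tDel{\widetilde\Delta}
\def\hD{\widehat D}\def\hot{\mathbin{\widehat\otimes}}
\def\dR{\mathrm{dR}}\def\HT{\mathrm{HT}}\def\syn{\mathrm{syn}}
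\def\rel{\mathrm{rel}}\def\FG{\mathrm{FG}}\def\qG{q\mathrm{G}}
\def\Fil{\mathrm{Fil}}\def\RHom{R\mathrm{Hom}}\def\Ker{\operatorname{Ker}}

\begin{document}
\title{Prismatic $F$-gauges and $q$-connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $p$-adic complete intersection $R$ flat over the Witt ring $W$ of a perfect field, we prove that prismatic $F$-gauges on $R$ are equivalent to quasi-nilpotent graded modules with Frobenius over an explicit ring of $q$-differential operators. There is no restriction on the prime, the Hodge--Tate weights, or the torsion of the coefficients. For $R=W$, the ring is a deformation of a Weyl algebra in one variable, and syntomic cohomology is computed by a complex with three terms.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $k$ be a perfect field of characteristic $p$, and put $W=W(k)$. An $F$-gauge over $k$, in the sense of J.-M.~Fontaine and U.~Jannsen \cite{FJ}, is a graded module over $W[u,t]/(ut-p)$ whose two ends are identified by a Frobenius-semilinear map. V.~Drinfeld \cite{Dr}, and B.~Bhatt and J.~Lurie (see \cite{Bh}), extended this notion to $p$-adic rings $R$. Their prismatic $F$-gauges are the quasi-coherent complexes on a stack $R^{\syn}$, and they serve as coefficients for syntomic cohomology. In mixed characteristic, it has remained a problem to describe them again by a module with finitely many operators. Even for $R=\Z_p$, answers were known only for special classes of objects (Remark \ref{rmk:history}). We solve this problem for complete intersections flat over $W$.

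Put $e=p$ if $p$ is odd, and $e=4$ if $p=2$. Let $H$ be the torsion subgroup of $\Z_p^\times$. We equip $\tA=W[[q-1]]$ with the lifting of Frobenius $\varphi\colon q\mapsto q^p$ and the $W$-automorphisms $\sigma_a\colon q\mapsto q^a$ $(a\in\Z_p^\times)$. The ring $A=\tA^H$ is $W[[d]]$, where
\[
d=p+\sum_{h\in H}(q^h-1).
\]
Put $\gamma_0=\sigma_{1-e}$, and define $\alpha,c\in A$ by
\[
\gamma_0(d)=(1+\alpha)d,\qquad \varphi(\alpha)=c\,\alpha d.
\]
For $p=2$, this gives $\varphi(d)=d^2-2$, $\alpha=d^2-4$, and $c=d$.

We grade $A[u,t]/(ut-d)$ by $\deg u=1$ and $\deg t=-1$, and extend $\gamma_0$ to it by $\gamma_0(u)=(1+\alpha)u$ and $\gamma_0(t)=t$. The operator $\nabla=(\gamma_0-1)/\alpha u$ on this ring satisfies $\nabla(u)=1$ and $\nabla(t)=0$. A \emph{connection} on a graded module $M$ is an additive map $\nabla$ of degree $-1$ such that
\[
\nabla(bm)=\gamma_0(b)\nabla(m)+\nabla(b)m.
\]
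It induces the operator $\partial=t^{-1}\nabla$ on $M^{\dR}=M[1/t]^0$, and the operator $\theta=u\nabla$ on $M^{\HT}=M[1/u]^0$.

\begin{theorem}[Corollaries \ref{cor:coh} and \ref{cor:syn}]\label{thm:introW}
The category of coherent $F$-gauges on $W$ is equivalent to the category of triples $(M,\nabla,\varphi_M)$ of the following kind: $M$ is a finitely generated graded $A[u,t]/(ut-d)$-module, $\nabla$ is a connection on $M$, and $\varphi_M\colon M^{\HT}\to M^{\dR}$ is a $\varphi$-semilinear map with bijective linearization such that
\[
\partial\circ\varphi_M=c\,\varphi_M\circ\theta.
\]
The syntomic cohomology of the $F$-gauge is computed by the complex
\begin{equation}\label{eq:three}
M^0\longrightarrow M^{-1}\oplus M^{\dR}\longrightarrow M^{\dR}
\end{equation}
with differentials $m\mapsto(\nabla m,\,m-\varphi_M(m))$ and $(a,b)\mapsto t^{-1}a-c\,\varphi_M(ua)-\partial b$.
\end{theorem}

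For the general statement, let $R_0$ be a $p$-complete and $p$-completely \'etale algebra over $W[T_1^{\pm1},\ldots,T_n^{\pm1}]$. Let $R=R_0/(f_1,\ldots,f_r)$, where $p,f_1,\ldots,f_r$ is a regular sequence. Every flat local complete intersection topologically of finite type over $W$ is covered by such affines. This includes smooth and semistable formal schemes over a finite extension of $W$ of any ramification. From the prismatic envelope of $R_0[[d]]\to R$ we construct a graded ring $\CB(R)$, and from it a ring $\CD(R)$ of $q$-differential operators in $n+1$ directions. When $R=R_0$, we have $\CB(R)=R_0[[d]][u,t]/(ut-d)$.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
The stable $\infty$-category of all prismatic $F$-gauges on $R$ is equivalent to that of complete quasi-nilpotent complexes $M$ of graded $\CD(R)$-modules equipped with a horizontal isomorphism $\varphi^*M^{\HT}\cong M^{\dR}$. Quasi-nilpotence is automatic if $M$ is perfect over $\CB(R)$.
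\end{theorem}

The main step is a Poincar\'e lemma. For a suitable semiperfectoid $R$-algebra $S$, the Rees ring of the Nygaard filtration on the prismatic cohomology of $S$ is the derived ring of horizontal elements of $\CB(S)$. Modulo $t$, this comes down to a computation with divided powers. That computation settles the Hodge--Tate end, and Frobenius carries the result to the de Rham end. The same passage from one end to the other identifies the essential image.

\begin{remark}\label{rmk:history}
(1) G.~Terentiuk, V.~Vologodsky, and Y.~Xu \cite{TVX} describe $F$-gauges on $W$ with Hodge--Tate weights in $[0,p-2]$ by Fontaine--Laffaille modules \cite{FL}. In characteristic $p$, descriptions by connections are available; see for instance C.~Lazda \cite{La}.

(2) Reflexive $F$-gauges on $\Z_p$ are equivalent to crystalline lattices \cite[\S6.6]{Bh}, and hence to Wach modules by L.~Berger \cite{Be}. Abhinandan \cite{Ab} compares Wach modules with analytic prismatic $F$-crystals in higher dimension. These results do not cover general coherent objects. For example, the triple $(k[u]/(u^p),\nabla,0)$ in Theorem \ref{thm:introW} is a nonzero $F$-gauge whose underlying crystal is zero. The reduced locus of $\Z_p^{\syn}$ is described in \cite[\S6.2, \S6.5]{Bh}, where a Weyl algebra in characteristic $p$ already appears.

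(3) Prismatic crystals, which carry no filtration, have been described by $q$-Higgs fields by M.~Morrow and T.~Tsuji \cite{MT}, \cite{Ts1} in the relative case, and by M.~Gros, B.~Le Stum, and A.~Quir\'os \cite{GLQ} and Z.~Liu \cite{Li} in absolute cases. We use the technique of \cite{Ts1}, \cite[\S\S2--4]{Ts2} of dividing automorphisms of a prismatic envelope to obtain twisted derivations. The monomial decomposition in Lemma \ref{lem:geom} is a variant of the one in \cite{MT}, \cite[\S9]{Ts2}. For odd $p$, the prism $(A,(d))$ and the use of one automorphism of it come from \cite[\S3.8]{BL}.

(4) Operators which lower the Nygaard filtration occur in the work of B.~Antieau, A.~Krause, and T.~Nikolaus \cite{AKN} on the cohomology of Breuil--Kisin twists. On the Hodge--Tate side, they occur in the work of H.~Gao and T.~Liu \cite{GaL}.

(5) Theorem \ref{thm:intro} is a statement about a framed affine. We do not give formulas for a change of framing.
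\end{remark}

In \S\ref{sec:gauge} we recall $F$-gauges, and in \S\ref{sec:prism} we collect facts on $A$. The rings of operators are constructed in \S\ref{sec:ops} and attached to embeddings in \S\ref{sec:emb}. The Poincar\'e lemma occupies \S\ref{sec:poincare}. The equivalence is proved for semiperfectoid rings in \S\ref{sec:local}, and is descended to $R$ in \S\ref{sec:global}.

Derived categories are stable $\infty$-categories. A graded complex is \emph{complete} if each graded component is derived $(p,d)$-complete, or derived $(p,I)$-complete when we work over a prism with ideal $I$. For a graded ring $\mathcal A$, we write $\hD(\mathcal A)$ for the category of complete complexes of graded left $\mathcal A$-modules. The symbol $\hot$ denotes the completed derived tensor product, and quotients such as $M/(p,t)$ are derived. A module is \emph{topologically free} if it is the completion of a free module. We put $[a]_x=(x^a-1)/(x-1)=\sum_{m\geq1}\binom am(x-1)^{m-1}$.

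\section{Nygaard filtrations, gauges, and $F$-gauges}\label{sec:gauge}
We use quasisyntomic and quasiregular semiperfectoid (qrsp) rings as in \cite[\S4]{BMS}. For a qrsp ring $S$, let $(\Delta_S,I)$ be its initial prism \cite[\S7]{BS}. Put
\[
\CR(S)=\bigoplus_{i\in\Z}\Fil^i\Delta_S,\qquad
\Fil^i\Delta_S=\{x\in\Delta_S\mid\varphi(x)\in I^i\},
\]
and let $t$ be the element $1$ placed in degree $-1$. If the $p$-completed cotangent complex of a homomorphism $S_0\to S$ is a $p$-completely flat module placed in degree $-1$, we denote this module by $N_{S/S_0}$. Divided power algebras $\Gamma_S(N)$ are $p$-completed in each degree.

\begin{proposition}[{\cite[Theorem 12.2]{BS}, \cite[\S5.5]{Bh}, \cite[\S2]{GL}}]\label{prop:qrsp}
Let $S_0\to S$ be a homomorphism from a perfectoid ring to a qrsp ring. Let $\xi$ generate $\Fil^1\Delta_{S_0}$, and let $v\in\CR(S)$ be $\xi$ placed in degree $1$.

(1) The map $\varphi/\varphi(\xi)^i$ identifies $(\CR(S)/t)^i$ with the $i$th step of the conjugate filtration of $\Delta_S/I$ relative to $S_0$. In particular, $\CR(S)/(t,v)\cong\Gamma_S(N_{S/S_0})$ as graded rings.

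(2) Frobenius induces an isomorphism $\CR(S)[1/v]^\wedge\cong\bigoplus_{i\in\Z}I^i$.

(3) For a quasisyntomic cover $S\to S'$ by a qrsp ring, the map $\CR(S)\to\CR(S')$ is completely faithfully flat. For any qrsp $S$-algebra $S''$, we have $\CR(S')\hot_{\CR(S)}\CR(S'')\cong\CR(S'\hot_SS'')$.
\end{proposition}

We recall how (2) and (3) follow from (1). Claim (2) is checked modulo $(p,\xi)$, where it says that the conjugate filtration is exhaustive. Claim (3) holds modulo $(t,v)$ by the exact sequence
\[
0\to S'\hot_SN_{S/S_0}\to N_{S'/S_0}\to N_{S'/S}\to0
\]
of $p$-completely flat modules. It then holds modulo $t$, since the rings modulo $t$ are nonnegatively graded. Inverting $v$ gives it for $\Delta/I$, and hence for $\Delta$, that is, after inverting $t$. Both assertions of (3) can be tested modulo $t$ and after inverting $t$.

\begin{definition}[{\cite[\S6.1]{Bh}, \cite[\S2]{GL}}]\label{def:FG}
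(1) A \emph{gauge} on a qrsp ring $S$ is an object $E$ of $\hD(\CR(S))$. We define complete complexes of $\Delta_S$-modules by
\[
E^{\dR}=(E[1/t]^\wedge)^0,\qquad
E^{\HT}=\Bigl(\bigl(\textstyle\bigoplus_{i\in\Z}I^i\bigr)\hot_{\varphi,\CR(S)}E\Bigr)^0.
\]
An \emph{$F$-gauge} on $S$ is a gauge with an isomorphism $E^{\HT}\cong E^{\dR}$. We write $\FG(S)$ for the category of $F$-gauges on $S$.

(2) For a quasisyntomic ring $R$, put $\FG(R)=\lim\FG(S^\bullet)$, where $S^\bullet$ is the \v Cech nerve of any qrsp cover of $R$. This is the category of quasi-coherent complexes on $R^{\syn}$. The \emph{syntomic cohomology} of $E\in\FG(R)$ is the mapping complex from the unit object to $E$.

(3) An object $E$ is \emph{perfect} if its value on a qrsp cover is perfect modulo $(p,I)$. For $R$ smooth over $W$, it is \emph{coherent} if in addition its value on a perfectoid cover is concentrated in cohomological degree $0$.
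\end{definition}

\section{The cyclotomic prism}\label{sec:prism}
We keep the notation $\tA$, $H$, $A$, $d$, and $\gamma_0$ of the Introduction. The element $d$ vanishes at a primitive $e$th root of unity $\zeta$, and it has the same value $p$ at $q=1$ as the cyclotomic polynomial $\Phi_e(q)$. Hence $d\in\Phi_e(q)\tA^\times$, and $\tA$ is free of rank $\#H$ over $W[[d]]$. Since $W[[d]]$ is normal, it equals $A$. The pair $(A,(d))$ is a bounded prism. Put
\[
\mu=(q^e-1)/d\in(q^{e/p}-1)\tA^\times.
\]
We have $\varphi(\mu)\in\mu d\tA^\times$. The group $\Z_p^\times$ acts trivially on $\tA/\mu$, and $\gamma_0$ acts trivially on $\tA/\mu d$. For an $A$-module or a complex $M$, put $\tM=\tA\otimes_AM$.

\begin{lemma}\label{lem:A}
(1) We have $\alpha\equiv-e\bmod d$, $A\cap\mu\tA=\alpha A$, and $\varphi(\alpha)\in\alpha dA$.

(2) For a flat $A$-module $M$, we have $\tM^H=M$ and $M\cap\mu\tM=\alpha M$.

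(3) Let $N$ be a $\mu$-torsion free $\tA$-module with a semilinear action of $H$ which is trivial modulo $\mu$. Then $\tA\otimes_AN^H\cong N$.
\end{lemma}

\begin{proof}
(1) The function $d$ has a simple zero at $\zeta$, and $\zeta^{1-e}=\zeta$. So $\gamma_0(d)/d$ takes the value $1-e$ at $\zeta$, which gives the congruence. If $p$ is odd, then $A\cap\mu\tA=(d-p)A$. This ideal contains $\alpha$, and the congruence shows that $\alpha/(d-p)$ is a unit. If $p=2$, then $A\cap\mu\tA$ consists of the series vanishing at $d=\pm2$, and $\alpha=d^2-4$. Finally, $\varphi(\alpha)\in A\cap\mu d\tA=\alpha dA$.

(2) This follows from the case $M=A$ by flatness.

(3) Let $p$ be odd. The element $\pi=\sum_{h\in H}h^{-1}(q^h-1)$ generates $\mu\tA$ and satisfies $\sigma_h(\pi)=h\pi$. Let $N_j$ be the eigenspace of $N$ for the character $h\mapsto h^j$. The assumption gives $N_j=\pi N_{j-1}$ for $1\leq j\leq p-2$. Hence $N=\bigoplus_{j=0}^{p-2}\pi^jN^H$, and the same holds for $\tA$.

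Let $p=2$. For $x\in N$, write $x-\sigma_{-1}(x)=(q-q^{-1})y$. Then $x=(x-qy)+qy$ is the unique expression of $x$ as an element of $N^H+qN^H$.
\end{proof}

For odd $p$, the next proof adapts the argument for the invertibility of $\gamma-1$ on the kernel of $\psi$ in the theory of $(\varphi,\Gamma)$-modules \cite{He}.

\begin{lemma}\label{lem:cartier}
Let $E$ be a topologically free $A$-module with a semilinear operator $\gamma_0=1+\alpha\theta$. Let $\gamma_0$ act diagonally on $\varphi^*E=A\otimes_{\varphi,A}E$, and put $\partial=(\gamma_0-1)/\alpha d$ on $\varphi^*E$. If $\theta$ is surjective, then $\partial$ is surjective, and $x\mapsto1\otimes x$ induces $\Ker\theta\cong\Ker\partial$.
\end{lemma}

\begin{proof}
The operator $\partial$ is defined because $\varphi(\alpha)\in\alpha dA$. If $p=2$, then $\varphi^*E=(1\otimes E)\oplus(d\otimes E)$, and
\[
\partial(1\otimes x)=d\otimes\theta x,\qquad
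\partial(d\otimes x)=1\otimes\bigl(x+(d+2)(d-1)\theta x\bigr).
\]
Since $\theta$ preserves each $(2,d)^jE$, the operator $1+(d+2)(d-1)\theta$ is bijective. The claim follows.

Let $p$ be odd, and put $\rho=q^p-1=\mu d$. We have
\[
\tA\otimes_A\varphi^*E=\tA\otimes_{\varphi,\tA}\tE=F_0\oplus F_1,\qquad
F_0=1\otimes\tE,\quad F_1=\bigoplus_{i=1}^{p-1}q^i\otimes\tE.
\]
Both summands are stable under $H$, $\gamma_0$, and multiplication by $\rho$. With the operator $\eta=(\gamma_0-1)/(q-1)$ on $\tE$, we have
\[
(\gamma_0-1)(q^i\otimes x)=\rho\,q^i\otimes\bigl([-i]_q+q^{-i}\eta\bigr)x.
\]
The elements $\alpha$, $d$, and $\gamma_0(q-1)/(q-1)-1$ lie in $(p,(q-1)^{p-1})$. Therefore $\eta$ raises the $(q-1)$-adic filtration of $\tE/p$ by at least $p-2\geq1$. For $1\leq i\leq p-1$, the operator $[-i]_q+q^{-i}\eta$ is thus bijective modulo $p$, and hence bijective. So $\gamma_0-1\colon F_1\to\rho F_1$ is bijective.

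Take $H$-invariants and use Lemma \ref{lem:A} (2). We find that the complex $\gamma_0-1\colon\varphi^*E\to\alpha d\,\varphi^*E$ is the direct sum of an acyclic complex and $F_0^H\to(\rho F_0)^H$. The latter is isomorphic to $\gamma_0-1\colon E\to\alpha E$.
\end{proof}

\section{Twisted derivations and $q$-differential operators}\label{sec:ops}
Fix $R_0$ and $T_1,\ldots,T_n$ as in the Introduction. We give $P=R_0[[d]]$ the structure of a $\delta$-$A$-algebra with $\varphi(T_i)=T_i^p$. By \'etaleness, $\Z_p^n$ acts on $\tP$ by $\tA$-linear $\delta$-automorphisms, trivial modulo $q^e-1$, with $(b_1,\ldots,b_n)$ sending $T_i$ to $q^{eb_i}T_i$. Let $\gamma_1,\ldots,\gamma_n$ be its standard basis. Letting $\sigma_a$ act $R_0$-linearly, we have $\sigma_a\gamma_i\sigma_a^{-1}=\gamma_i^a$. Put
\[
G=\Z_p^n\rtimes(H\times\gamma_0^{\Z}),\qquad
G_1=\Z_p^n\rtimes\gamma_0^{\Z},\qquad B=P[u,t]/(ut-d).
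\]
Then $G$ acts trivially on $\tP/\mu$, and $G_1$ acts trivially on $\tP/\mu d$. The group $G$ acts on $\widetilde B$ by $g(t)=t$ and $g(u)=(g(d)/d)u$.

\begin{definition}\label{def:small}
(1) A graded $B$-module $M$ is \emph{admissible} if each $M^i$ is topologically free over $A$ and $u$ is injective on $M$.

(2) A \emph{small action} on such a module is a graded semilinear action of $G$ on $\tM$ such that $H$ acts through the factor $\tA$ and $G_1$ acts trivially on $\tM/\mu u\tM$.

(3) A \emph{small algebra} is an admissible commutative graded $B$-algebra $\CB$ with a small action by ring automorphisms. Small actions on $\CB$-modules are required to be semilinear over $\tCB$.
\end{definition}

For $g\in\Z_p^n$, the operator $g^{p^m}$ is trivial modulo $(p,\mu)^m$. So $\gamma_i^a$ acts by the binomial series in $\gamma_i-1$. By Lemma \ref{lem:A} (2), we have $(\gamma_0-1)M\subset\alpha uM$. A small action therefore gives operators of degree $-1$
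\begin{equation}\label{eq:nabla}
\nabla_i=\frac{\gamma_i-1}{\mu u}\ \text{ on }\tM\quad(1\leq i\leq n),\qquad
\nabla_0=\frac{\gamma_0-1}{\alpha u}\ \text{ on }M,
\end{equation}
which satisfy $\nabla_i(bm)=\gamma_i(b)\nabla_i(m)+\nabla_i(b)m$.

Let $\CB$ be a small algebra. Form the skew polynomial ring $\tCB[\nabla_1,\ldots,\nabla_n]$ in commuting variables of degree $-1$, with $\nabla_ib=\gamma_i(b)\nabla_i+\nabla_i(b)$. The ring $\tA$ and the elements $u$, $t$ are central in it. Let $\tCE$ be its completion, and put $g_i=1+\mu u\nabla_i\in\tCE$.

\begin{lemma}\label{lem:E}
The action of $H\times\gamma_0^\Z$ on $\tCB$ extends to $\tCE$ by
\[
\sigma_a(\nabla_i)=[a]_{q^e}^{-1}\,[a]_{g_i}\,\nabla_i.
\]
The ring $\CE=\tCE^H$ satisfies $\tA\otimes_A\CE=\tCE$ and $(\gamma_0-1)\CE\subset\alpha u\CE$.
\end{lemma}

\begin{proof}
Since $\mu u$ is regular, the defining relations say that the $g_i$ commute and that $g_ib=\gamma_i(b)g_i$. Since $\sigma_a(\mu u)=[a]_{q^e}\mu u$, the formula says that $\sigma_a(g_i)=g_i^a$. It therefore respects the relations and the group law.

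We have $q^e-1=\mu ut$, so $\sigma_a(\nabla_i)\equiv\nabla_i\bmod\mu u$. Hence the maps $(\sigma_h-1)/\mu$ $(h\in H)$ and $(\gamma_0-1)/\mu u$ are defined on $\tCB[\nabla_1,\ldots,\nabla_n]$. By the twisted Leibniz rule they send $(p,d)^{j+1}$ into $(p,d)^j$, so they extend to $\tCE$. Now apply Lemma \ref{lem:A} (3) and (2).
\end{proof}

\begin{definition}\label{def:D}
We define $\CD_\CB$ to be the graded Ore extension $\CE[\nabla_0]$, where $\deg\nabla_0=-1$ and
\[
\nabla_0x=\gamma_0(x)\nabla_0+\frac{\gamma_0(x)-x}{\alpha u}\qquad(x\in\CE).
\]
\end{definition}

If $R_0=W$ and $\CB=B$, a graded $\CD_\CB$-module is a graded module with connection in the sense of the Introduction.

\begin{lemma}\label{lem:action}
On an admissible $\CB$-module $M$, the formulas \eqref{eq:nabla} give a bijection between small actions and graded $\CD_\CB$-module structures extending the $\CB$-module structure. In particular, $\CB$ is a $\CD_\CB$-module.
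\end{lemma}

\begin{proof}
A small action makes the complete module $\tM$ an $\tCE$-module, on which $H\times\gamma_0^\Z$ acts semilinearly. So $M$ is an $\CE$-module, and $\nabla_0$ satisfies the relation in Definition \ref{def:D}. Conversely, let $\gamma_i^a$ act by $g_i^a$, and let $\gamma_0$ act on $M$ by $1+\alpha u\nabla_0$. The latter operator is semilinear over $\CE$, and it is bijective because $M$ is $\alpha$-adically complete. This defines a small action.
\end{proof}

Write $\CD=\CD_\CB$. The element $z=\varphi(d)$ is central in $\CE$ and satisfies
\[
\nabla_0z=z\bigl((1+\varphi(\alpha))\nabla_0+ct\bigr).
\]
Hence $z\CD=\CD z$, and the completion $R\varprojlim_m\CD/(p^m,z^m)\otimes^L_\CD M$ of a complex of $\CD$-modules is again a complex of $\CD$-modules. For a homomorphism $\CB\to\CB'$ of small algebras, we have
\begin{equation}\label{eq:bc}
\CB'\hot_\CB M\xrightarrow{\ \cong\ }\CD_{\CB'}\hot_{\CD_\CB}M.
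\end{equation}
Indeed, it suffices to treat $M=\CD_\CB$. After tensoring with $\tA$ and reducing modulo $(p,d)$, both sides are then free on the monomials in $\nabla_0,\ldots,\nabla_n$.

Using graded mapping complexes, put
\[
h(M)=\RHom_\CD(\CB,M),\qquad h'(M)=\RHom_\CE(\CB,M).
\]

\begin{lemma}\label{lem:h}
(1) The complex $\tA\otimes_Ah'(M)$ is the Koszul complex $K(\tM;\nabla_1,\ldots,\nabla_n)$.

(2) The complex $h(M)$ is the fiber of a natural endomorphism $\nabla_0$ of $h'(M)$ of degree $-1$. For a discrete $M$, this endomorphism acts on $H^0(h'(M))\subset M$ by the given operator $\nabla_0$.

(3) The functor $h$ preserves all limits and colimits of complexes of graded $\CD$-modules.
\end{lemma}

\begin{proof}
The Koszul complex of the right multiplications by $\nabla_1,\ldots,\nabla_n$ on $\tCE$ resolves $\tCB$, because it is a split resolution of $\tCB$-modules before completion. This gives (1).

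The standard presentation of a module over an Ore extension reads
\[
0\to\CD\otimes_{\gamma_0,\CE}\CB\to\CD\otimes_\CE\CB\to\CB\to0,\qquad
x\otimes b\mapsto x\nabla_0\otimes b-x\otimes\nabla_0(b).
\]
The map $x\otimes b\mapsto x\otimes\gamma_0(b)$ identifies the first term with the second. The differential then becomes $x\otimes1\mapsto x\nabla_0\otimes1$. This gives (2), and (3) follows.
\end{proof}

\begin{definition}\label{def:nilp}
A graded $\CD$-module is \emph{locally bounded} if it is a union of graded submodules, each of which vanishes in all sufficiently negative degrees. An object $M$ of $\hD(\CD)$ is \emph{quasi-nilpotent} if all cohomology modules of $M/(p,t)$ are locally bounded.
\end{definition}

\begin{lemma}\label{lem:cons}
Let $f$ be a morphism between quasi-nilpotent objects of $\hD(\CD)$ such that $h(f)$ is an isomorphism. Then $f$ is an isomorphism modulo $t$.
\end{lemma}

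\begin{proof}
Let $C$ be the cone of $f$ modulo $(p,t)$. By $p$-completeness, it suffices to show that $C=0$. Its cohomology modules are extensions of locally bounded modules.

The functor $h'(-)[\nabla_0^{-1}]$ preserves colimits and has cohomological amplitude in $[0,n]$. It kills every module that vanishes in sufficiently negative degrees, since $\nabla_0$ has degree $-1$. Hence it kills $C$. On the other hand, $\nabla_0$ is invertible on $h'(C)$ because $h(C)=0$. Thus $h'(C)=0$. Now $\nabla_1,\ldots,\nabla_n$ commute, act locally nilpotently on the cohomology of $\widetilde C$, and have an acyclic Koszul complex. This forces $\widetilde C=0$.
\end{proof}

\section{Gauges associated to framed embeddings}\label{sec:emb}
The Frobenius of $P$ is finite free, with basis the monomials in $d,T_1,\ldots,T_n$ whose exponents are less than $p$. So the completed perfection $P_\infty$ of $P$ is topologically free over $P$, with a basis containing $1$. The perfectoid ring $R_{0,\infty}=P_\infty/d$ is a quasisyntomic cover of $R_0$.

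\begin{definition}\label{def:Q}
Let $\CQ$ be the category of $p$-complete $p$-torsion free $R_0$-algebras $R$ such that $L_{R/R_0}[-1]$ is $p$-completely flat and $R/p$ is generated over $R_0$ by $p$th powers. For $R\in\CQ$, put $R_\infty=R\hot_{R_0}R_{0,\infty}$. We call an $R_0$-algebra \emph{large} if it is qrsp and $p$-torsion free, and admits an $R_0$-homomorphism from $R_{0,\infty}$.
\end{definition}

The category $\CQ$ contains the complete intersections of the Introduction. It also contains every large $S$, by the exact sequence
\begin{equation}\label{eq:conormal}
0\to N_{S/W}\to N_{S/R_0}\to S\otimes_{R_0}\widehat\Omega^1_{R_0/W}\to0.
\end{equation}
For $R\in\CQ$, the map $R\to R_\infty$ is a quasisyntomic cover, and all terms of its \v Cech nerve are large.

Let $R\in\CQ$. By the Hodge--Tate comparison, the derived prismatic cohomology $\Delta_{R/P}$ is discrete and topologically free over $A$, and it is a prism \cite[Lemma 7.7]{BS}. For $R=R_0/(f_1,\ldots,f_r)$ as in the Introduction, it is the envelope $P\{f_1/d,\ldots,f_r/d\}^\wedge$ \cite[Example 7.9]{BS}. Put $\Delta^{(1)}_{R/P}=P\otimes_{\varphi,P}\Delta_{R/P}$ and $\varphi_\rel(a\otimes x)=a\varphi(x)$, and define
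\[
\CB(R)=\bigoplus_{i\in\Z}\CB(R)^i,\qquad
\CB(R)^i=\{f\in\Delta^{(1)}_{R/P}\mid\varphi_\rel(f)\in d^i\Delta_{R/P}\}.
\]
This is a graded algebra over $\CB(R_0)=B$, and $\CB(R)/t$ vanishes in negative degrees.

\begin{proposition}\label{prop:B}
Let $R\in\CQ$.

(1) The algebra $\CB(R)$ is admissible, and $P_\infty\hot_P\CB(R)\cong\CR(R_\infty)$.

(2) We have $\CB(R)/(t,u)\cong\Gamma_R(N_{R/R_0})$ and $\CB(R)[1/u]^\wedge\cong\Delta_{R/P}[u^{\pm1}]$.

(3) Let $S^\bullet$ be the \v Cech nerve of $R\to R_\infty$. Then $\CB(R)\to\CB(S^0)$ is completely faithfully flat, and its completed \v Cech nerve is $\CB(S^\bullet)$.
\end{proposition}

\begin{proof}
(1) Let $i\geq0$. The quotient $\Delta^{(1)}_{R/P}/\CB(R)^i$ embeds in $\Delta_{R/P}/d^i$, so it is $p$-torsion free and killed by $d^i$. It follows that the complete $A$-module $\CB(R)^i$ is completely flat, and hence topologically free. It also follows that its adic topology is induced by that of $\Delta^{(1)}_{R/P}$. The element $u$ is regular because $d$ is.

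Base change and \cite[Proposition 7.10]{BS} give $P_\infty\hot_P\Delta_{R/P}=\Delta_{R_\infty}$. Hence $a\otimes x\mapsto\varphi^{-1}(a)x$ defines an isomorphism
\[
P_\infty\hot_P\Delta^{(1)}_{R/P}=P_\infty\hot_{\varphi,P}\Delta_{R/P}\xrightarrow{\ \cong\ }\Delta_{R_\infty},
\]
which carries $1\otimes\varphi_\rel$ to $\varphi$. Expanding in a topological basis of $P_\infty$, we see that it carries $P_\infty\hot_P\CB(R)^i$ onto $\Fil^i\Delta_{R_\infty}$.

(2), (3) Under (1), $u$ becomes the element $v$ of Proposition \ref{prop:qrsp} for $R_{0,\infty}\to R_\infty$ and $\xi=\varphi^{-1}(d)$. The conjugate filtration commutes with base change. So the claims follow from that proposition by descent along $P\to P_\infty$; the isomorphisms in (2) are induced by the maps $\varphi_\rel/d^i$.
\end{proof}

The group $G$ acts on the prism $\tP$, and it acts on the $\tP/d$-algebra $\widetilde R=R\otimes_WW[\zeta]$ through the second factor. Hence it acts on $\tDel_{R/P}=\Delta_{\widetilde R/\tP}$, on $\tDel^{(1)}_{R/P}=\tP\otimes_{\varphi,\tP}\tDel_{R/P}$, and on $\tCB(R)$.

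\begin{proposition}\label{prop:small}
The rings $\CB(R)$, $\CB(R)[1/t]$, and $\CB(R)[1/u]^\wedge$ are small algebras.
\end{proposition}

\begin{proof}
The pair $(\tP/\mu,(d))$ is a bounded prism, in which $(d)=(p)$. Since $R$ is $p$-torsion free, base change gives
\[
\tDel_{R/P}/\mu=\Delta_{(\widetilde R/\mu)/(\tP/\mu)}.
\]
The group $G$ acts trivially on $\widetilde R/\mu$ and $\tP/\mu$, and therefore on this ring. Since $g(d)/d\equiv1\bmod\mu$, the claim for $\CB(R)[1/u]^\wedge$ follows. As $\varphi(\mu)\in\mu d\tA$, the group $G_1$ acts trivially on $\tDel^{(1)}_{R/P}/\mu d$. This gives the claim for $\CB(R)[1/t]$.

Let $g\in G_1$ and $f\in\tCB(R)^i$ with $i\geq1$. Write $(g-1)f=\mu df'$ and $\varphi_\rel(f)=d^ix$. Then
\[
\mu d\,\varphi_\rel(f')=(g-1)(d^ix)\in\mu d^i\tDel_{R/P}.
\]
So $f'\in\tCB(R)^{i-1}$, as required.
\end{proof}

Put $\CD(R)=\CD_{\CB(R)}$. Let $\CD^\dR(R)$ and $\CD^\HT(R)$ be the degree $0$ parts of the rings of operators of $\CB(R)[1/t]$ and $\CB(R)[1/u]^\wedge$, respectively. They contain $\partial_0=t^{-1}\nabla_0$ and $\theta_0=u\nabla_0$, and after tensoring with $\tA$ they contain $\partial_i=t^{-1}\nabla_i$ and $\theta_i=u\nabla_i$. By \eqref{eq:bc}, an object $M$ of $\hD(\CD(R))$ gives complete complexes
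\[
M^\dR=(M[1/t]^\wedge)^0,\qquad M^\HT=(M[1/u]^\wedge)^0
\]
over these two rings. Again by \eqref{eq:bc}, the functor $N\mapsto N[t^{\pm1}]$ identifies complete complexes of $\CD^\dR(R)$-modules with the objects of $\hD(\CD(R))$ on which $t$ is invertible.

\begin{construction}\label{con:frob}
Let $E$ be a $\CD^\HT(R)$-module topologically free over $A$, and put $\varphi^*E=P\otimes_{\varphi,P}E$. By Lemma \ref{lem:action}, $G$ acts on $\tE$, and $G_1$ acts trivially modulo $\mu$. The diagonal action of $G_1$ on $\tP\otimes_{\varphi,\tP}\tE$ is then trivial modulo $\mu d$. So $\varphi^*E$ is a $\CD^\dR(R)$-module, and
\begin{equation}\label{eq:frob}
\partial_0(1\otimes x)=c\otimes\theta_0x,\qquad
\partial_i(1\otimes x)=\frac{\varphi(\mu)}{\mu d}\otimes\theta_ix\quad(1\leq i\leq n).
\end{equation}
Taking for $E$ the completion of $\CD^\HT(R)$, we obtain a bimodule. The completed tensor product with it extends $\varphi^*$ to all complete complexes. On underlying complexes, this functor is $P\otimes_{\varphi,P}-$. It commutes with scalar extension in $R$.
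\end{construction}

\begin{definition}\label{def:qgauge}
A \emph{$q$-gauge} on $R\in\CQ$ is a quasi-nilpotent object $M$ of $\hD(\CD(R))$ with an isomorphism $\varphi_M\colon\varphi^*M^\HT\cong M^\dR$ over $\CD^\dR(R)$. We write $\qG(R)$ for the category of $q$-gauges on $R$.
\end{definition}

Let $S$ be large. Initiality gives a homomorphism of prisms $\Delta_S\to\Delta_{S/P}$. Its composition with $x\mapsto1\otimes x$ defines a graded homomorphism $\CR(S)\to\CB(S)$. The image is fixed by $G$, again by initiality, and is therefore central in $\CD(S)$. The ideal $I$ generates $\varphi(d)\CB(S)$, so the two meanings of completeness agree.

\begin{lemma}\label{lem:RB}
For a large $S$, the ring $\CB(S)$ is completely flat over $\CR(S)$. For a homomorphism $S\to S'$ of large algebras, we have $\CB(S)\hot_{\CR(S)}\CR(S')\cong\CB(S')$. For any $v\in\CR(S)$ as in Proposition \ref{prop:qrsp}, we have $\CB(S)[1/v]^\wedge\cong\CB(S)[1/u]^\wedge$.
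\end{lemma}

\begin{proof}
The composition $\CR(S)\to\CB(S)\to\CR(S_\infty)$ is induced by the cover $S\to S_\infty$. After applying $P_\infty\hot_P-$, the first two claims thus become Proposition \ref{prop:qrsp} (3). The element $v$ is invertible in $\CB(S)[1/u]^\wedge$, because $\varphi(\xi)$ generates $d\Delta_{S/P}$. This gives the last map. After applying $P_\infty\hot_P-$, both of its sides become $\bigoplus_{i\in\Z}I^i\Delta_{S_\infty}$ by Proposition \ref{prop:qrsp} (2).
\end{proof}

\section{The Poincar\'e lemma}\label{sec:poincare}

\begin{theorem}\label{thm:poincare}
For a large $S$, the natural map $\CR(S)\to h(\CB(S))$ is an isomorphism.
\end{theorem}

We write $\CB_A(S)$ for the ring $\CB(S)$ formed with $W$ and $A$ in place of $R_0$ and $P$. The map $\CR(S)\to\CB(S)$ factors through it. We treat the geometric directions and the arithmetic direction separately.

\begin{lemma}\label{lem:geom}
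The map $\tCB_A(S)\to K(\tCB(S);\nabla_1,\ldots,\nabla_n)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $C$ be the cone. It is a complete complex of graded $\tA[u,t]/(ut-d)$-modules.

(Step 1) We show that $C/t=0$. By Proposition \ref{prop:B} (2), the map $\tCB_A(S)\to\tCB(S)$ modulo $(t,u)$ is
\[
\Lambda:=\tS\otimes_S\Gamma_S(N_{S/W})\longrightarrow\tS\otimes_S\Gamma_S(N_{S/R_0}).
\]
The $\nabla_i$ induce $\Lambda$-linear derivations of the target. Choose $a_j\in\Delta_S$ lifting $T_j\in S=\Delta_S/\Fil^1\Delta_S$, and put
\[
z_j=T_j\otimes1-1\otimes a_j\in\CB(S)^1.
\]
Then $\nabla_i(z_j)=\delta_{ij}T_j$. So $(\nabla_i)_i$ maps $\tS\otimes_S(N_{S/R_0}/N_{S/W})$ onto $\tS^n$. By \eqref{eq:conormal}, the source is free of rank $n$. Hence this map is bijective, and the $z_j$ form a basis of the source.

Thus $\tCB(S)/(t,u)$ is the divided power polynomial ring $\Lambda\langle z_1,\ldots,z_n\rangle$. It is $p$-torsion free, so $\nabla_i=T_i\,\partial/\partial z_i$ on it. The divided power Poincar\'e lemma gives $C/(t,u)=0$. Since $C/t$ vanishes in negative degrees, we obtain $C/t=0$.

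(Step 2) As $d=ut$, Step 1 implies $C[1/u]^\wedge=0$. With $E=\tDel_{S/P}$, this says that
\begin{equation}\label{eq:HTgeom}
\tDel_{S/A}\xrightarrow{\ \cong\ }K(E;\theta_1,\ldots,\theta_n).
\end{equation}
Moreover, each $\theta_i$ is locally nilpotent on $E/(p,d)=\varinjlim_u(\tCB(S)/(p,t))^j$, because $\theta_i^m=u^m\nabla_i^m$ and $\nabla_i$ lowers the degree.

(Step 3) Put $E'=\tA\otimes_{\varphi,\tA}E$. The relative Frobenius of $\tP$ over $\tA$ is free on the monomials $T^m$ with $m\in\{0,\ldots,p-1\}^n$. Hence
\[
\tDel^{(1)}_{S/P}=\bigoplus_mT^m\otimes E'.
\]
The operator $\partial_i$ preserves the summand of index $m$, and acts on it by
\[
[m_i]_{q^e}+q^{em_i}\frac{\varphi(\mu)}{\mu d}\,(1\otimes\theta_i).
\]
If $m_i\neq0$, this $\tA$-linear operator is bijective modulo $(p,\varphi(d))$ by Step 2, and hence bijective. So only $m=0$ contributes to the Koszul cohomology. Since $\varphi(\mu)/\mu d$ is a unit, \eqref{eq:HTgeom} shows that its contribution is $\tA\otimes_{\varphi,\tA}\tDel_{S/A}=\tDel^{(1)}_{S/A}$. Thus $C[1/t]=0$, and Step 1 gives $C=0$.
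\end{proof}

\begin{lemma}\label{lem:arith}
The sequence $0\to\CR(S)\to\CB_A(S)\xrightarrow{\nabla_0}\CB_A(S)\to0$ is exact.
\end{lemma}

\begin{proof}
In this proof we take $R_0=W$ and $P=A$. By Lemma \ref{lem:RB}, we may assume that $S$ is the perfectoid ring $W_\infty=A_\infty/d$. Then $\CR(S)=\Delta_S[v,t]/(vt-\xi)$. Let $C$ be the complex of $\CR(S)$-modules in the statement.

(Step 1) We show that $C/t=0$. We have $S_\infty=S\hot_WW_\infty$. Proposition \ref{prop:B} (1), and Proposition \ref{prop:qrsp} (1) for $S\to S_\infty$, give
\[
W_\infty\hot_W\bigl(\CB_A(S)/(t,v)\bigr)\cong\Gamma_{S_\infty}(N_{S_\infty/S}).
\]
The module $N_{S_\infty/S}$ is a scalar extension of $N_{W_\infty/W}$, which is free of rank one because $W_\infty$ is perfectoid. The operator $1\otimes\nabla_0$ is $S_\infty$-linear and sends $u$ to $1$. So $u$ is a basis of $N_{S_\infty/S}$, and $u^m/m!$ is a basis in degree $m$. We have $\nabla_0(u^m)=[m]_{1+\alpha}u^{m-1}$ and $\alpha\equiv-e\bmod t$. Since the ring is $p$-torsion free, it follows that
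\[
(1\otimes\nabla_0)\Bigl(\frac{u^m}{m!}\Bigr)=\frac{[m]_{1-e}}{m}\cdot\frac{u^{m-1}}{(m-1)!}\qquad(m\geq1).
\]
The factor $[m]_{1-e}/m$ lies in $\Z_p^\times$; this is the reason for taking $e=4$ when $p=2$. Hence $C/(t,v)=0$. Since $C/t$ vanishes in negative degrees, $C/t=0$.

(Step 2) Step 1 implies $C[1/v]^\wedge=0$. By Lemma \ref{lem:RB} and Proposition \ref{prop:B} (2), the operator $v\nabla_0$ on $\Delta_{S/A}$ is therefore surjective with kernel $\Delta_S$. The same holds for $\theta_0=u\nabla_0$, since $u/v$ is a unit. By Lemma \ref{lem:cartier}, the operator $\partial_0$ on $\Delta^{(1)}_{S/A}$ is surjective with kernel $1\otimes\Delta_S$. Thus $C[1/t]=0$, and Step 1 gives $C=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poincare}]
By Lemmas \ref{lem:h} (1) and \ref{lem:geom}, the complex $h'(\CB(S))$ is the submodule $\CB_A(S)$ of $\CB(S)$. Now apply Lemmas \ref{lem:h} (2) and \ref{lem:arith}.
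\end{proof}

\section{Comparison with $F$-gauges: the semiperfectoid case}\label{sec:local}
Let $S$ be large. The bimodule $\CB(S)$ defines a functor
\[
\Phi\colon\hD(\CR(S))\longrightarrow\hD(\CD(S)),\qquad E\mapsto\CB(S)\hot_{\CR(S)}E,
\]
with right adjoint $h$. Proposition \ref{prop:B} (2) gives $\Phi(E)^\HT=\Delta_{S/P}\hot_{\Delta_S}E^\HT$. We thus have isomorphisms over $\CD^\dR(S)$
\begin{equation}\label{eq:ends}
\varphi^*\Phi(E)^\HT\cong\Delta^{(1)}_{S/P}\hot_{\Delta_S}E^\HT,\qquad
\Phi(E)^\dR\cong\Delta^{(1)}_{S/P}\hot_{\Delta_S}E^\dR.
\end{equation}
In both of them, $\Delta_S$ acts through $x\mapsto1\otimes x$. So an $F$-gauge structure on $E$ induces an isomorphism $\varphi^*\Phi(E)^\HT\cong\Phi(E)^\dR$.

\begin{theorem}\label{thm:local}
The functor $\Phi$ induces an equivalence $\FG(S)\simeq\qG(S)$.
\end{theorem}

\begin{lemma}\label{lem:ff}
The functor $\Phi$ is fully faithful on gauges, and its values are quasi-nilpotent.
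\end{lemma}

\begin{proof}
By Lemma \ref{lem:h} (3), the functor $h$ commutes with tensor products over the central ring $\CR(S)$ and with completion. So Theorem \ref{thm:poincare} gives $h\Phi(E)\cong h(\CB(S))\hot_{\CR(S)}E\cong E$.

By the flatness in Lemma \ref{lem:RB}, we have
\[
H^j(\Phi(E)/(p,t))=\CB(S)/(p,t)\otimes_{\CR(S)/(p,t)}H^j(E/(p,t)).
\]
This is a quotient of a direct sum of graded shifts of the $\CD(S)$-module $\CB(S)/(p,t)$, which vanishes in negative degrees. Hence it is locally bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Apply Lemma \ref{lem:ff} to gauges on which $t$ is invertible. It shows that $\Delta^{(1)}_{S/P}\hot_{\Delta_S}-$ is fully faithful as a functor to complete complexes over $\CD^\dR(S)$. By \eqref{eq:ends}, the functor $\FG(S)\to\qG(S)$ is therefore fully faithful. Its essential image consists of the pairs $(M,\varphi_M)$ with $M$ in the essential image of $\Phi$.

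Let $(M,\varphi_M)$ be any $q$-gauge. Put $E=h(M)$, and let $C$ be the cone of the counit $\Phi(E)\to M$. We have $h(C)=0$. By Lemmas \ref{lem:cons} and \ref{lem:ff}, the element $t$ is invertible on $C$. Hence $C^\HT=0$, and
\[
M^\dR\cong\varphi^*M^\HT\cong\varphi^*\Phi(E)^\HT\cong\Delta^{(1)}_{S/P}\hot_{\Delta_S}E^\HT.
\]
This means that $M[1/t]^\wedge\cong\Phi(E^\HT[t^{\pm1}])$. So the counit is an isomorphism for $M[1/t]^\wedge$. Since $\Phi$ and $h$ commute with $(-)[1/t]^\wedge$, the cone of that counit is $C[1/t]^\wedge=C$. Thus $C=0$.
\end{proof}

\section{Comparison with $F$-gauges: the general case}\label{sec:global}

\begin{theorem}\label{thm:main}
For $R\in\CQ$, there is an equivalence $\FG(R)\simeq\qG(R)$, functorial in $R$, which sends the unit object to $\CB(R)$. If $E$ corresponds to $(M,\varphi_M)$, then the gauge underlying $E(R_\infty)$ is $P_\infty\hot_PM$.
\end{theorem}

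Let $S^\bullet$ be the \v Cech nerve of $R\to R_\infty$.

\begin{lemma}\label{lem:descent}
Scalar extension gives an equivalence $\qG(R)\simeq\lim\qG(S^\bullet)$.
\end{lemma}

\begin{proof}
The functor $\hD(\CD(R))\to\lim\hD(\CD(S^\bullet))$ has totalization as its right adjoint. By \eqref{eq:bc}, both functors commute with forgetting the operators. The unit and counit are therefore isomorphisms, by Proposition \ref{prop:B} (3) and faithfully flat descent for complete graded complexes. Restricting to objects on which $t$ is invertible, we obtain descent for $\CD^\dR$ as well. The functors $M\mapsto M^\dR$ and $M\mapsto\varphi^*M^\HT$ commute with scalar extension, so the isomorphisms $\varphi_M$ descend.

It remains to consider quasi-nilpotence. For $S=S^m$, scalar extension replaces a cohomology module $N$ of $M/(p,t)$ by
\[
N'=\CB(S)/(p,t)\otimes_{\CB(R)/(p,t)}N.
\]
If $N$ is locally bounded, so is $N'$, because $\CB(S)/(p,t)$ is nonnegatively graded. The converse holds because $N$ is a $\CD(R)$-submodule of $N'$ by faithful flatness.
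\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The functors and isomorphisms in \S\ref{sec:local} come from discrete bimodules and homomorphisms between them, all functorial in $S$. So Theorem \ref{thm:local} gives an equivalence of cosimplicial categories $\FG(S^\bullet)\simeq\qG(S^\bullet)$. Taking the limit and using Lemma \ref{lem:descent}, we obtain the first claim.

For $S=R_\infty$, the construction gives
\[
\CB(S)\hot_{\CB(R)}M\cong\CB(S)\hot_{\CR(S)}E(S).
\]
Extend scalars along $\CB(S)\to\CR(S_\infty)\to\CR(S)$, where the second map is induced by the multiplication $S\hot_{R_0}R_{0,\infty}\to S$. This composition is the identity on $\CR(S)$, and on $\CB(R)$ it is the map of Proposition \ref{prop:B} (1). The second claim follows.
\end{proof}

If $M$ is perfect over $\CB(R)$, then $M/t$ vanishes in sufficiently negative degrees, so $M$ is quasi-nilpotent. This completes the proof of Theorem \ref{thm:intro}.

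\begin{corollary}\label{cor:coh}
The category of coherent $F$-gauges on $R_0$ is equivalent to the category of graded $\CD(R_0)$-modules $M$, finitely generated over $B$, equipped with a $\CD^\dR(R_0)$-linear isomorphism $\varphi^*(M[1/u]^0)\cong M[1/t]^0$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main} and flat descent, $E$ is perfect if and only if $M/(p,d)$ is perfect over $B/(p,d)$. The ring $B$ is regular of finite dimension, and its graded components are complete. By the derived Nakayama lemma, the condition is thus equivalent to $M$ having bounded and finitely generated cohomology. Such an $M$ is perfect over $B$, and hence quasi-nilpotent. We then have $E(R_{0,\infty})=P_\infty\otimes_PM$, which is discrete if and only if $M$ is.

For a finitely generated graded $B$-module, $t$ is bijective in sufficiently negative degrees, and $u$ is bijective in sufficiently positive degrees. So no completion is needed in forming $M^\dR$ and $M^\HT$. Both $M^\dR$ and $\varphi^*M^\HT$ are discrete, and the resulting full subcategory of $\qG(R_0)$ is the ordinary category in the statement.
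\end{proof}

For $R_0=W$, formula \eqref{eq:frob} turns Corollary \ref{cor:coh} into the first claim of Theorem \ref{thm:introW}.

\begin{corollary}\label{cor:syn}
The syntomic cohomology of a coherent $F$-gauge on $W$ is computed by the complex \eqref{eq:three}.
\end{corollary}

\begin{proof}
Write $\CD=\CD(W)$. By Theorem \ref{thm:main}, the cohomology is the fiber of the difference of the two maps
\[
\RHom_\CD(B,M)^0\longrightarrow\RHom_{\CD^\dR}(A,M^\dR)
\]
induced by $(-)^\dR$, and by $\varphi^*(-)^\HT$ together with $\varphi_M$. Resolve $B$ and $A$ by the right multiplications by $\nabla_0$ and $\partial_0$. The source becomes $\nabla\colon M^0\to M^{-1}$, and the target becomes $\partial\colon M^\dR\to M^\dR$. The first map is $(m,a)\mapsto(m,t^{-1}a)$. In the bimodule of Construction \ref{con:frob} we have $\partial_0(1\otimes1)=c\otimes\theta_0$, so the second map is $(m,a)\mapsto(\varphi_M(m),c\,\varphi_M(ua))$. The fiber of the difference is \eqref{eq:three}.
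\end{proof}

\begin{thebibliography}{99}
\bibitem{Ab} Abhinandan, \emph{Prismatic $F$-crystals and Wach modules}, arXiv:2405.18245.
\bibitem{AKN} B.~Antieau, A.~Krause, and T.~Nikolaus, \emph{On the $K$-theory of $\Z/p^n$}, arXiv:2405.04329.
\bibitem{Be} L.~Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. \textbf{140} (2004), 1473--1498.
\bibitem{Bh} B.~Bhatt, \emph{Prismatic $F$-gauges}, lecture notes, Princeton University, 2022.
\bibitem{BL} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.
\bibitem{BMS} B.~Bhatt, M.~Morrow, and P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{129} (2019), 199--310.
\bibitem{BS} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. \textbf{196} (2022), 1135--1275.
\bibitem{Dr} V.~Drinfeld, \emph{Prismatization}, Selecta Math. (N.S.) \textbf{30} (2024).
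\bibitem{FJ} J.-M.~Fontaine and U.~Jannsen, \emph{Frobenius gauges and a new theory of $p$-torsion sheaves in characteristic $p$}, Doc. Math. \textbf{26} (2021), 65--101.
\bibitem{FL} J.-M.~Fontaine and G.~Laffaille, \emph{Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 547--608.
\bibitem{GaL} H.~Gao and T.~Liu, \emph{Integral Sen theory and integral Hodge filtration}, preprint, 2024.
\bibitem{GLQ} M.~Gros, B.~Le Stum, and A.~Quir\'os, \emph{Absolute calculus and prismatic crystals on cyclotomic rings}, preprint, 2023.
\bibitem{GL} H.~Guo and S.~Li, \emph{Frobenius height of prismatic cohomology with coefficients}, arXiv:2309.06663.
\bibitem{He} L.~Herr, \emph{Sur la cohomologie galoisienne des corps $p$-adiques}, Bull. Soc. Math. France \textbf{126} (1998), 563--600.
\bibitem{La} C.~Lazda, \emph{Local Tate duality for syntomic cohomology in positive characteristic}, arXiv:2610.21622.
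\bibitem{Li} Z.~Liu, \emph{A stacky approach to prismatic crystals via $q$-prism charts}, preprint, 2025.
\bibitem{MT} M.~Morrow and T.~Tsuji, \emph{Generalised representations as $q$-connections in integral $p$-adic Hodge theory}, arXiv:2010.04059.
\bibitem{TVX} G.~Terentiuk, V.~Vologodsky, and Y.~Xu, \emph{Prismatic $F$-gauges and Fontaine--Laffaille modules}, preprint.
\bibitem{Ts1} T.~Tsuji, \emph{Prismatic crystals and $q$-Higgs fields}, arXiv:2403.11676.
\bibitem{Ts2} T.~Tsuji, \emph{Prismatic cohomology and $A_{\inf}$-cohomology with coefficients}, arXiv preprint, 2025.
\end{thebibliography}
\end{document}
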